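\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\se}{\mathsf{e}}
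\newcommand{\so}{\mathsf{s}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ONE}{\operatorname{ONE}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Ground states are not generically periodic]{Ground states are not generically periodic in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37A99; Secondary: 37B51, 37B52, 37D35, 37L60, 52C23, 82B20.}
\keywords{Typical periodic optimization, maximizing measure, ground state, Wang tiles, quasicrystal, coupled map lattice}

\begin{abstract}
We show that typical periodic optimization fails for the full shift on $\Z^d$, for every $d\ge2$: an open set of Lipschitz functions share a unique maximizing measure, whose support contains no periodic orbit. The example comes from an aperiodic set of Wang tiles whose ground state is unchanged by every small short-range perturbation of the energy. Joint typical periodic optimization consequently fails for lattices of coupled expanding circle maps. By contrast, generic maximizing measures have zero entropy in every dimension.
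\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Contreras \cite{Co16} proved that the ground states of an expanding map are generically periodic. Hao, Huang, Jenkinson \& Li \cite{HHJL25} proved that this remains true when the map is varied together with the potential. For a full shift, Contreras' theorem says that a typical one-dimensional lattice gas with short-range interactions is a crystal at zero temperature. Whether the same holds in two or three dimensions is the lattice form of the crystal problem. We show that it does not.

\begin{theorem*}
For every $d\ge2$ there is a nonempty open set of Lipschitz functions on $\{0,1\}^{\Z^d}$, all having the same unique maximizing measure, whose support contains no periodic orbit.
\end{theorem*}

Behind this result is a quasicrystal which is as stable, at zero temperature, as a crystal can be.

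\begin{theorem*}
There is a translation-invariant nearest-neighbour interaction on $\Z^2$, with finitely many states per site, whose unique ground state measure is aperiodic and remains the unique ground state measure under all small perturbations with exponential, or fast enough polynomial, decay.
\end{theorem*}

Varying the dynamics does not restore periodicity. For a chain of weakly coupled expanding circle maps, we find an open set of pairs (coupling, potential) for which the maximizing measure is periodic neither in time nor in space. What does survive in every dimension is that generic ground states have zero entropy.

The main idea is to combine a self-simulating tile set with the masking used in zero-knowledge proofs. The tiles pass information from each scale to the next, and this forces aperiodicity. They do so in a way that leaves the count of every pattern unaffected by that information, so a perturbation of the energy has nothing to gain by corrupting it.

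\section{Statement of results}\label{s:results}

\subsection{Background}

Hunt \& Ott \cite{HO96} and Yuan \& Hunt \cite{YH99} conjectured that, for a chaotic system, a typical regular function is maximized by a periodic orbit; see the survey \cite{Je19}. In its topological form this property is called \emph{typical periodic optimization} (TPO). For Lipschitz functions it was proved for expanding maps in \cite{Co16}, and for Axiom~A systems in \cite{HLMXZ25}. Measure-theoretic versions were obtained by Gao, Shen \& Zhang \cite{GSZ25} for analytic expanding circle maps, and by Hao, Koval \& Li \cite{HKL26} for subshifts of finite type. Following a suggestion of Yang, Hunt \& Ott \cite{YHO00}, the articles \cite{HHJL25,HHJL26} establish \emph{Joint TPO}, in which the system and the function both vary. Huang, Jenkinson, Xu \& Zhang \cite{HJXZ26a,HJXZ26b} have constructed subshifts without TPO, including beta-shifts; these are necessarily not of finite type. All of these results concern the iterates of a single map.

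On $\Z^2$, the aperiodic tile sets of Berger \cite{Be66} and Robinson \cite{Ro71} give finite-range interactions with no periodic ground state, as Radin \cite{Ra85} observed. This does not contradict TPO, since such interactions might be exceptional. Indeed the Robinson ground state is unstable: this was shown by Mi\k{e}kisz \& Radin \cite{MR86} and, in the language of ergodic optimization, by Gonschorowski, Quas \& Siefken \cite{GQS21}.

The closest earlier result is due to Mi\k{e}kisz \cite{Mi97}. He constructed a nonperiodic ground state that is stable under a restricted class of two-body perturbations. He also related stability under general finite-range perturbations to a \emph{strict boundary condition}, requiring the count of each pattern in a region to fluctuate by at most a multiple of the perimeter; see also \cite{Mi99}. To our knowledge it has remained open whether any aperiodic finite-range model satisfies this condition for all patterns, or is stable under all finite-range perturbations. The robustness of tilings against \emph{random} errors, studied in \cite{DRS12}, is a different matter: in an optimization problem the errors are placed where they pay best.

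\subsection{Stably aperiodic optimization}

Let $\cA$ be a finite alphabet, and let $\Sigma\subseteq\cA^{\Z^d}$ be a nonempty subshift, with shift action $(S^nx)_m=x_{m+n}$. Write $\cM(\Sigma)$ for its set of invariant Borel probability measures, and $\nu(\phi)$ for $\int\phi\,\mathrm{d}\nu$. A measure in $\cM(\Sigma)$ is \emph{maximizing} for a continuous function $\phi$ if it attains
\[
Q(\phi):=\max_{\nu\in\cM(\Sigma)}\nu(\phi).
\]
Equivalently, it is a ground state for the energy per site $-\phi$. A configuration is \emph{periodic} if its orbit is finite.

Let $B_r:=[-r,r]^d\cap\Z^d$, and let $\var_r\phi$ be the supremum of $|\phi(x)-\phi(y)|$ over those $x,y\in\Sigma$ that agree on $B_r$. For $\theta\in(0,1)$, the Banach spaces $\Lip_\theta(\Sigma)$ and $\cV(\Sigma)$ are defined by the norms
\[
\|\phi\|_\theta:=\|\phi\|_\infty+\sup_{r\ge0}\theta^{-r}\var_r\phi,
\qquad
\|\phi\|_\cV:=\|\phi\|_\infty+\sum_{r\ge1}r^{d-1}\var_r\phi .
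\]
Each $\Lip_\theta(\Sigma)$ embeds continuously in $\cV(\Sigma)$.

\begin{thmx}[Failure of Individual TPO]\label{t:A}
Let $d\ge2$. Let $\Sigma\subseteq\cA^{\Z^d}$ be a subshift of finite type containing a periodic configuration, together with a different configuration that agrees with it outside a finite set. Then there exist a locally constant function $\phi_0$, and a measure $\mu\in\cM(\Sigma)$ whose support contains no periodic configuration, such that $\mu$ is the unique maximizing measure for every $\phi$ in a neighbourhood of $\phi_0$ in $\cV(\Sigma)$.
\end{thmx}

The hypothesis holds for every full shift on at least two letters, and for the hard-core model. For these systems, periodic optimization is therefore neither generic nor prevalent in any of the spaces $\Lip_\theta(\Sigma)$. It also fails on an open subset of the finite-dimensional space of potentials of any given, sufficiently large, range.

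Theorem~\ref{t:A} is deduced from a result on tilings. A \emph{Wang tile} is a quadruple of colours $t=(t^\sw,t^\se,t^\so,t^\sn)$, attached to the west, east, south and north sides of a unit square. For a finite set $\cT$ of tiles, $x\in\cT^{\Z^2}$ has a \emph{defect} at $n$ if $x_n^\se\ne x_{n+e_1}^\sw$ or $x_n^\sn\ne x_{n+e_2}^\so$. A \emph{tiling} is a configuration without defects. Let $D$ be the set of configurations with a defect at the origin. We say that a function has \emph{radius} $r$ if it depends only on the coordinates in $B_r$.

\begin{thmx}[A stable aperiodic tile set]\label{t:B}
There is a finite set $\cT$ of Wang tiles whose set $X$ of tilings is nonempty and carries a unique invariant measure $\mu$, and there is a constant $C$, such that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item No tiling is fixed by a nonzero translation.
\item For every $\nu\in\cM(\cT^{\Z^2})$ and every function $\phi$ of radius $r\ge1$,
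\[
|\nu(\phi)-\mu(\phi)|\le Cr^2\,\|\phi\|_\infty\,\nu(D).
\]
\item For every locally constant $\phi$ there is a constant $C_\phi$ such that
\[
\Bigl|\sum_{n\in\Lambda}\phi(S^nx)-\mu(\phi)\,|\Lambda|\Bigr|\le C_\phi\,|\partial\Lambda|
\]
for all $x\in X$ and all finite $\Lambda\subset\Z^2$.
\end{enumerate}
\end{thmx}

Here $\partial\Lambda$ is the set of sites of $\Lambda$ with a nearest neighbour outside $\Lambda$, so (iii) is the strict boundary condition for all patterns. The essential feature of (ii) is that it is \emph{linear} in the density of defects. It implies that $\mu$ is the unique maximizing measure for $-\one_D+\phi$ whenever $\|\phi\|_\cV$ is small (Lemma~\ref{l:lock}). The exponent $2$ is optimal, even among periodic tilings (Remark~\ref{r:sharp}).

We next allow the dynamics to vary. Let $\TT=\R/\Z$, fix $\theta\in(0,1)$, and equip $\TT^\Z$ with the shift $S$ and the metric $\sup_n\theta^{|n|}|x_n-y_n|$. For an integer $\lambda\ge2$ and a \emph{coupling} $\psi$ in the space $\Lip(\TT^\Z)$ of real Lipschitz functions, define the coupled map lattice
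\[
(T_\psi x)_n:=\lambda x_n+\psi(S^nx)\pmod 1 .
\]
This is the standard model of space-time chaos \cite{BS88}. We maximize over the measures invariant under both $S$ and $T_\psi$.

\begin{thmx}[Failure of Joint TPO]\label{t:C}
For every sufficiently large integer $\lambda$ there is a $C^\infty$ function $\phi_0$ of $(x_0,x_1)$ with the following property. For all $(\psi,\phi)$ in a neighbourhood of $(0,\phi_0)$ in $\Lip(\TT^\Z)\times\Lip(\TT^\Z)$, the $(T_\psi,\phi)$-maximizing measure is unique, and no point $x$ of its support satisfies $T_\psi^kx=S^ix$ with $k\ge0$ and $(i,k)\ne(0,0)$.
\end{thmx}

Thus the Joint TPO theorem for expanding maps \cite[Theorem~A]{HHJL25} does not extend to an infinite chain of such maps.

Finally, the generic zero entropy theorem of Morris \cite{Mo08}, which was a step towards Contreras' theorem, does hold in every dimension.

\begin{thmx}[Typical zero-entropy optimization]\label{t:D}
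Let $d\ge1$, let $\theta\in(0,1)$, and let $\Sigma\subseteq\cA^{\Z^d}$ be a nonempty subshift of finite type. For a residual set of $\phi\in\Lip_\theta(\Sigma)$, every maximizing measure has zero entropy.
\end{thmx}

Two limitations should be noted. When $d\ge3$, the configurations constructed for Theorem~\ref{t:A} have infinite orbits, but they are periodic in $d-2$ directions. Also, all our results concern zero temperature.

\subsection{Balanced tile sets: heuristic overview of the proofs}

\begin{enumerate}[label=\textbf{Step \arabic*:},leftmargin=*]
\item \emph{(Exact counting).} Suppose that every tiling splits into supertiles of side $N^k$, and that the number of copies of a given pattern of size $r$ is the same in all supertiles of some side comparable to $r$, up to terms that cancel between neighbours. A defect spoils only boundedly many of these supertiles, so it changes the count by $O(r^2)$. This gives Theorem~\ref{t:B}(ii). Exact counting of this kind is a cohomological property of tilings, studied by Sadun \cite{Sa11}.

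\item \emph{(Self-simulation).} Supertiles are enforced by the method of G\'acs \cite{Ga01} and Durand, Romashchenko \& Shen \cite{DRS12}. Each tile knows its position in an $N\times N$ block. The block contains a circuit which checks that the block behaves like a tile of the same set, reading the circuit's own description in order to do so. The difficulty is that different blocks carry different data, and so contain different tiles.

\item \emph{(Masking).} We write the circuit as a system of equalities and inequalities between three-valued variables. Each variable is carried on six parallel lanes, one for each permutation of its values. A constraint then sees every admissible pair of values equally often, whatever the data. This is the mechanism of the zero-knowledge proof of $3$-colourability of Goldreich, Micali \& Wigderson \cite{GMW91}.

\item \emph{(Separation).} A tile knows which lane it lies on, so masking does not hide the data from a function of that tile. It does so one scale higher. The circuit checks the position and the data of the simulated tile in separate regions, so that no tile of the block sees both the lane and the data of the simulated tile. This resembles the probing security of Ishai, Sahai \& Wagner \cite{ISW03}. After two changes of scale, every count is constant up to cancelling terms.
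\end{enumerate}

The proofs are self-contained, and use no theorem from these sources.

\subsection{Organisation of the article}

In Section~\ref{s:stability} we define balanced tile sets and show that they have the properties in Theorem~\ref{t:B}. In Section~\ref{s:construction} we construct one. Theorems~\ref{t:A}, \ref{t:C} and~\ref{t:D} are proved in Sections~\ref{s:individual}, \ref{s:joint} and~\ref{s:entropy} respectively. The last of these is independent of the others, and ends with a question.

\subsection{Notation}

Intervals used as index sets consist of integers, and $e_1,\dots,e_d$ is the standard basis of $\Z^d$. The indicator function of a set $E$ is $\one_E$. A finite block of tiles is \emph{defect-free} if all adjacent tiles within it match. In Sections~\ref{s:stability} and~\ref{s:individual}, constants implied by $O(\cdot)$ do not depend on $r$, $\phi$ or $\nu$.

\section{Stability: balanced tile sets}\label{s:stability}

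\subsection{Stable subshifts}

A clopen set $D\subseteq\cA^{\Z^d}$ defines the subshift of finite type $\{x:S^nx\notin D\text{ for all }n\}$. We say that $x$ has a \emph{defect} at $n$ if $S^nx\in D$.

\begin{definition}\label{d:stable}
The subshift $X$ defined by $D$ is \emph{stable} if there exist $\mu\in\cM(X)$ and $C>0$ such that
\begin{equation}\label{e:stable}
|\nu(\phi)-\mu(\phi)|\le Cr^d\,\|\phi\|_\infty\,\nu(D)
\end{equation}
for all $\nu\in\cM(\cA^{\Z^d})$ and all functions $\phi$ of radius $r\ge1$.
\end{definition}

In particular $\mu$ is then the only invariant measure on $X$.

\begin{lemma}\label{l:lock}
Let $X$ be stable, and let $\Sigma\supseteq X$ be a subshift of $\cA^{\Z^d}$. Suppose that the continuous function $F$ on $\Sigma$ vanishes on $X$, and that $\nu(F)\ge c\,\nu(D)$ for some $c>0$ and all $\nu\in\cM(\Sigma)$. Then $\mu$ is the unique maximizing measure for $-F+\phi$ whenever $\|\phi\|_\cV$ is sufficiently small.
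\end{lemma}

\begin{proof}
Choose functions $\phi_j$ of radius $2^j$ with $\|\phi-\phi_j\|_\infty\le\var_{2^j}\phi$ on $\Sigma$. Apply \eqref{e:stable} to $\phi_0$ and to each $\phi_{j+1}-\phi_j$, extended by zero to patterns that do not occur in $\Sigma$. Since $\var_r\phi$ is nonincreasing in $r$, summation gives
\[
|\nu(\phi)-\mu(\phi)|\le C'\|\phi\|_\cV\,\nu(D)
\]
for a constant $C'$. Hence $(\nu-\mu)(-F+\phi)\le-(c-C'\|\phi\|_\cV)\,\nu(D)$. If $\|\phi\|_\cV<c/C'$, this is negative unless $\nu(D)=0$, in which case $\nu=\mu$.
\end{proof}

\begin{rem}\label{r:sharp}
If $D\neq\emptyset$ and $X\ne\emptyset$, the factor $r^d$ in \eqref{e:stable} cannot be replaced by $o(r^d)$. Take a sample of $\mu$, and overwrite a fixed pattern from $D$ at the points of a uniformly random translate of $r\Z^d$. The resulting measure has $\nu(D)=O(r^{-d})$. The indicator of the event that there is a defect in $B_r$ has radius $r+O(1)$, and its integral is $1$ for $\nu$ and $0$ for $\mu$.
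\end{rem}

\subsection{Balanced tile sets}

Call a function on a tile set \emph{trivial} if it has the form
\begin{equation}\label{e:trivial}
t\mapsto c+u(t^\se)-u(t^\sw)+v(t^\sn)-v(t^\so),
\end{equation}
where $c$ is a constant and $u,v$ are functions of the colours.

\begin{definition}\label{d:balanced}
A nonempty finite tile set $\cT$ is \emph{balanced} if there exist $N\ge2$, a map $\pos\colon\cT\to(\Z/N\Z)^2$, and an injective map $\sigma\colon\cT\to\cT^{[0,N)^2}$, with the following properties.
\begin{enumerate}[label=\rm(B\arabic*)]
\item If $t^\se=(t')^\sw$ then $\pos t'=\pos t+e_1$. If $t^\sn=(t')^\so$ then $\pos t'=\pos t+e_2$.
\item The blocks $\sigma(t)$ are exactly the defect-free $N\times N$ blocks whose tile at each site $p$ has position $p$. Two blocks $\sigma(t)$ and $\sigma(t')$ match, horizontally or vertically, if and only if $t$ and $t'$ do.
\item The row or column of $\sigma(t)$ along each side depends only on the colour of $t$ on that side. The four corner tiles of $\sigma(t)$ do not depend on $t$.
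\item For $f\colon\cT\to\R$ put $\cR f(t):=\sum_pf(\sigma(t)_p)$. Then $\cR^2f$ is trivial for every $f$.
\end{enumerate}
\end{definition}

Applying $\sigma$ tile by tile $k$ times gives the \emph{$k$-supertiles} $\sigma^k(t)$, which are defect-free blocks of side $N^k$. By (B2), two of them match if and only if the corresponding tiles do. An occurrence of a $k$-supertile in a configuration is \emph{good} if it is the centre of a defect-free $3\times3$ array of $k$-supertiles.

\begin{lemma}\label{l:supertiles}
Let $\cT$ be balanced, and let $x\in\cT^{\Z^2}$.
\begin{enumerate}[label=\rm(\roman*)]
\item Distinct occurrences of $k$-supertiles in $x$ are disjoint.
\item If $x$ has no defect in $B_{5N^k}$, then the origin lies in a good occurrence of a $k$-supertile.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is clear for $k=0$. Suppose that $k\ge1$ and that two occurrences share a site. The position of the tile at that site shows that they are divided into $N\times N$ blocks by the same grid. Applying $\sigma^{-1}$ to these blocks gives two overlapping occurrences of $(k-1)$-supertiles, which coincide by induction.

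(ii) By (B1) and (B2), after removing fewer than $N$ rows or columns from each side, a defect-free rectangle is the image under $\sigma$ of a defect-free rectangle. Repeating this $k$ times removes fewer than $N+\dots+N^k\le2N^k$ of the original rows or columns from each side. So $B_{3N^k}$ is covered by a defect-free array of $k$-supertiles.
\end{proof}

\begin{prop}\label{p:balanced}
Every balanced tile set satisfies the conclusions of Theorem~\ref{t:B}.
\end{prop}

\begin{proof}
There are arbitrarily large supertiles, so $X\ne\emptyset$ by compactness. By Lemma~\ref{l:supertiles}, the occurrences of $k$-supertiles in a tiling partition $\Z^2$ along a translate of the grid $N^k\Z^2$. Any period therefore lies in $N^k\Z^2$ for all $k$, and this proves (i).

Let $\phi$ have radius $r\ge1$, and let $k$ be least such that $N^{k-1}\ge r$. By (B3), the ring of $(k-1)$-supertiles surrounding a good occurrence of $\sigma^k(t)$ is determined by $t$. So the sum of $\phi(S^nx)$ over the sites $n$ of such an occurrence is a number $f(t)$ depending only on $t$. If $\sigma^k(t)$ has no good occurrence in any configuration, put $f(t):=0$. Then $\|f\|_\infty\le N^{2k}\|\phi\|_\infty$.

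Put $L:=N^{k+2}$, so that $L=O(r)$. Every $k$-supertile inside a good occurrence of $\sigma^{k+2}(t)$ is good. Hence the sum of $\phi(S^nx)$ over such an occurrence is $\cR^2f(t)$, which has the form \eqref{e:trivial} by (B4). Since $\cT$ is finite, $c,u,v$ can be chosen to depend linearly on $f$. Thus
\begin{equation}\label{e:cuv}
|c|+\|u\|_\infty+\|v\|_\infty=O(L^2\|\phi\|_\infty).
\end{equation}

Now let $\nu\in\cM(\cT^{\Z^2})$ and $\ve:=\nu(D)$. Let $G$ be the event that $[0,L)^2$ is a good occurrence of a $(k+2)$-supertile, say $\sigma^{k+2}(t(x))$. Let $H$ be the event that the origin lies in no good occurrence of a $(k+2)$-supertile. By Lemma~\ref{l:supertiles}, $\nu(H)=O(L^2\ve)$, and the complement of $H$ is the disjoint union of the sets $S^nG$ with $n\in[0,L)^2$. By invariance,
\begin{equation}\label{e:transport}
\nu(G)=L^{-2}+O(\ve),\qquad
\nu(\phi)=\int_G\cR^2f(t(x))\,\mathrm{d}\nu+O(L^2\ve\|\phi\|_\infty).
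\end{equation}

It remains to treat the terms involving $u$ and $v$. Let $e=\pm e_1$ or $\pm e_2$. If $x\in G$ and $S^{Le}x\notin G$, then $Le+[0,L)^2$ is an occurrence that is not good. By Lemma~\ref{l:supertiles}(i), the translates $S^{Le+n}(G\setminus S^{-Le}G)$ with $n\in[0,L)^2$ are disjoint subsets of $H$. Therefore
\begin{equation}\label{e:edge}
\nu(G\setminus S^{-Le}G)\le L^{-2}\nu(H)=O(\ve).
\end{equation}
If $x$ and $S^{Le_1}x$ both lie in $G$, then $t(x)^\se=t(S^{Le_1}x)^\sw$. So invariance and \eqref{e:edge} give
\[
\int_G\bigl(u(t(x)^\se)-u(t(x)^\sw)\bigr)\,\mathrm{d}\nu=O(\ve\|u\|_\infty),
\]
and likewise for $v$. Combining this with \eqref{e:cuv} and \eqref{e:transport},
\[
\nu(\phi)=cL^{-2}+O(r^2\ve\|\phi\|_\infty).
\]
In particular every measure in $\cM(X)$ gives $\phi$ the integral $cL^{-2}$. So there is only one such measure, and (ii) follows.

For (iii), divide a tiling into $(k+2)$-supertiles. Each one that meets both $\Lambda$ and its complement contains a site of $\partial\Lambda$, so there are at most $|\partial\Lambda|$ of these. Each one contained in $\Lambda$ contributes $c=\mu(\phi)L^2$, together with four terms involving $u$ and $v$. These terms cancel, except on sides shared with a supertile not contained in $\Lambda$. For each such side, one of the two supertiles meets $\partial\Lambda$, so there are at most $4|\partial\Lambda|$ such sides.
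\end{proof}

\section{Self-simulation: a balanced tile set}\label{s:construction}

In view of Proposition~\ref{p:balanced}, Theorem~\ref{t:B} follows from:

\begin{theorem}\label{t:exists}
There exists a balanced tile set.
\end{theorem}

\subsection{Networks}

Let $\F:=\Z/3\Z$, and let $\mathfrak S$ be the group of its six permutations. A \emph{network}, drawn on a square array of \emph{cells}, is a family of horizontal and vertical \emph{segments}. Each segment is a run of at least two consecutive cells, and may run off the edge of the array instead of ending. We impose the following requirements.
\begin{itemize}
\item Parallel segments are disjoint. Perpendicular segments meet only in a cell where neither ends, called a \emph{crossing}.
\item Each crossing carries a relation between the value $x$ of the horizontal segment and the value $y$ of the vertical one. This is either no condition (a \emph{free} crossing), or $x=g(y)$, or $x\ne g(y)$, where $g\in\mathfrak S$.
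\item Every segment has at least one crossing of the form $x=g(y)$.
\item The west end of a horizontal segment may be a \emph{source}, which prescribes its value.
\end{itemize}
A \emph{solution} assigns an element of $\F$ to each segment, respecting all crossings and sources. The \emph{kind} of a cell is what is drawn in it, including any relation or prescribed value. There are finitely many kinds. A \emph{wire} is a chain of segments joined by crossings $x=y$.

\begin{lemma}\label{l:circuit}
For every Boolean circuit with $s$ gates and inputs in total, there is a network in a square of side $O(s)$, with a distinguished horizontal segment for each input, such that restriction to these segments is a bijection from the solutions to the accepted inputs. Each distinguished segment can be prolonged eastwards out of the square without meeting a further segment.
\end{lemma}

\begin{proof}
We first express the circuit by constraints $x=c$ and $x\ne g(y)$ on variables in $\F$. A variable $z$ is made Boolean by requiring it to differ from a variable with prescribed value $2$. Let $z$ be Boolean, let $w$ be a variable, and let $i\in\F$. Choose $g_\pm\in\mathfrak S$ with $g_\pm(0)=i$ and $g_\pm(1)=i\pm1$. Together, the two constraints $w\ne g_\pm(z)$ say that $z=1$ if and only if $w=i$.

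Imposing this on three Boolean variables $z_0,z_1,z_2$, with $i=0,1,2$ and the same new variable $w$, expresses the condition $\ONE(z_0,z_1,z_2)$ that exactly one of them equals $1$. The value of $w$ is then determined. Negation is given by $\ONE(z,\bar z,0)$. The conjunction $z$ of $x$ and $y$ is given by
\[
\ONE(z,z',\bar x),\qquad \ONE(z,z'',\bar y),\qquad \ONE(z',z'',z'''),
\]
and for each $(x,y)$ these conditions have exactly one solution $(z,z',z'',z''')$. Finally prescribe the value $1$ for the output.

There are $O(s)$ variables, and each pair of them is subject to at most two constraints. Give each variable one row and one column of a square grid of segments, joined by an equality on the diagonal. The constraints between $x$ and $y$ are placed at the two crossings of the row of one with the column of the other. Prescribed values are imposed by sources, and all other crossings are free.
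\end{proof}

\subsection{Masking}\label{ss:masking}

Enumerate $\mathfrak S=\{\pi_1,\dots,\pi_6\}$. Add to $\F$ a \emph{blank} value, fixed by every permutation. Given a solution of a network, each side of each cell carries the value of the segment passing through it, or the blank if there is none.

Replace each cell by a $7\times7$ block of unit squares, called \emph{sites}, with coordinates $(a,b)\in[0,7)^2$. Suppose that the cell carries $x$ on its east side and $y$ on its north side. The \emph{masked} solution labels the sides of the sites as follows.
\begin{itemize}
\item The east side of $(a,b)$ carries $\pi_b(x)$ if $b\ne0$, and is blank if $b=0$.
\item The north side of $(a,b)$ carries $\pi_a(y)$ if $a\ne0$, and is blank if $a=0$.
\end{itemize}
The west and south sides of the block are labelled by the same formulae, using the values on the west and south sides of the cell. Thus each segment becomes six parallel \emph{lanes}.

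The \emph{rule} $\rho(p)$ at a site $p$ with coordinates $(a,b)$ is the set of quadruples $(v^\sw,v^\se,v^\so,v^\sn)$ of values, blank or not, satisfying these conditions.
\begin{enumerate}[label=\rm(R\arabic*)]
\item The blank sides are exactly those which the above formulae leave blank. These do not depend on the solution.
\item Opposite sides which are both non-blank carry the same value.
\item If $a,b\ne0$ and the cell is a crossing, then $(\pi_b^{-1}v^\se,\pi_a^{-1}v^\sn)$ satisfies its relation. If $a,b\neq0$ and the cell is a source of value $c$, then $v^\se=\pi_b(c)$.
\end{enumerate}
The rule depends only on $(a,b)$ and the kind of the cell.

\begin{lemma}\label{l:mask}
For any network the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item Masking is a bijection from the solutions to the labellings of the sides of the sites which obey all the rules.
\item In each $7\times7$ block, the multiset of pairs $(\rho(p),\text{quadruple at }p)$ does not depend on the solution.
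\item Let $\kappa$ be a function on a $7\times7$ block which takes the same multiset of values on each of the rows $b=1,\dots,6$. Then the multiset of pairs $(\kappa(p),\text{east value at }p)$ does not depend on the solution. The same holds for columns and north values.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A masked solution obeys the rules. Conversely, in a labelling that obeys the rules, each lane has a constant value by (R1) and (R2). Consider a crossing $x=g(y)$, with lane values $x_b$ and $y_a$. By (R3), $\pi_b^{-1}x_b=g(\pi_a^{-1}y_a)$ for all $a,b\ne0$. Hence $\pi_b^{-1}x_b$ is independent of $b$, and $\pi_a^{-1}y_a$ is independent of $a$. Every segment has such a crossing, so the labelling is the masking of a unique assignment. This assignment is a solution by (R3).

(ii) The site $(0,0)$ is entirely blank. The six other sites of column $0$ have the same rule. Their non-blank sides, if any, carry $\pi_b(x)$ for a single $x\in\F$, and this takes each value in $\F$ twice. Row $0$ is symmetric.

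Now consider the $36$ remaining sites. At a source, their labels are prescribed. In a cell which is not a source and carries no relation, they have the same rule, and the non-blank entries of $(\pi_bx,\pi_ay)$ are equidistributed. At a crossing $x=g(y)$ or $x\ne g(y)$, the rule at $(a,b)$ imposes $v^\se=h(v^\sn)$ or $v^\se\ne h(v^\sn)$ respectively, where $h:=\pi_bg\pi_a^{-1}$. Each $h\in\mathfrak S$ occurs at six sites, one for each $a$, and there
\[
(h^{-1}v^\se,v^\sn)=(\pi_a(g^{-1}x),\pi_a(y)).
\]
As $a$ varies, this takes each pair of equal values twice in the first case, and each pair of distinct values once in the second.

(iii) Row $0$ is blank. In row $b\neq0$ the east value is constantly $\pi_b(x)$, and the multiset $\{\pi_1x,\dots,\pi_6x\}$ does not depend on $x\in\F$.
\end{proof}

\subsection{A module which reads its own description}

Let $k$ be a large integer, and put $m:=2^k$ and $N:=7m^2$. Write each \emph{position} $p=(p_1,p_2)\in(\Z/N\Z)^2$ as
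\[
p=7(mj+i)+(a,b),\qquad j,i\in[0,m)^2,\quad(a,b)\in[0,7)^2 .
\]
The \emph{code} of $p$ consists of the binary digits of
\begin{equation}\label{e:code}
j,\qquad i,\qquad (a+b)\bmod7,\qquad (a-b)\bmod 7 .
\end{equation}
It determines $p$. It will matter that the last two entries are used instead of $a$ and $b$.

A \emph{colour} is a pair consisting of a position and a value, the value being coded by two bits. A \emph{record} is a binary string made of the codes of four colours (west, east, south, north), and two further strings $\alpha,\beta\in\{0,1\}^k$. Its eight bits that code values are called \emph{value bits}, and all the others are called \emph{position bits}.

Assign distinct names in $\{0,1\}^k$ to the kinds of cell, and to $3k$ further symbols $P_1,\dots,P_{3k}$. For a name $\alpha$, and for $j\in[0,m)^2$ and $\beta\in\{0,1\}^k$, define a kind $K(\alpha,j,\beta)$ as follows. If $\alpha$ names a kind, it is that kind. If $\alpha$ names $P_s$, it is a source whose value is the $s$-th bit of the $3k$-bit string $(j,\beta)$.

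The module has the following Boolean variables:
\begin{itemize}
\item $3k$ \emph{parameter} bits, coding $J\in[0,m)^2$ and $U\in\{0,1\}^k$;
\item a record;
\item $4^4$ bits coding a set $\rho$ of quadruples of values;
\item four \emph{buses}, one for each side, each with the format of a record.
\end{itemize}
They are subject to the following conditions.
\begin{enumerate}[label=\rm(M\arabic*)]
\item The four positions in the record are $p-e_1,\ p,\ p-e_2,\ p$, for some position $p=7(mj+i)+(a,b)$.
\item If $i=J$ then $\alpha=U$. If $j=J$ then $\beta=U$.
\item The string $\alpha$ is a name, and $\rho$ is the rule at the site $(a,b)$ of a cell of kind $K(\alpha,j,\beta)$.
\item The quadruple of values in the record belongs to $\rho$.
\item Regard $J$ as a square of an $m\times m$ array. On each side of $J$ interior to the array, the bus equals the record. On each side of $J$ lying on the boundary of the array, the first colour of the bus is the colour of the record for that side, and all other bits of the bus are $0$.
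\end{enumerate}
We check these by two separate circuits.
\begin{itemize}
\item The \emph{position circuit} checks (M1), (M2), (M3), and (M5) for the position bits. Its inputs are $J$, $U$, $\rho$, and the position bits of the record and the buses.
\item The \emph{value circuit} checks (M4), and (M5) for the value bits. Its inputs are $J$, $\rho$, and the value bits of the record and the buses.
\end{itemize}
The conditions involve only comparisons, decrements, the selection of a bit, and tables of bounded size. So both circuits can be taken of size polynomial in $k$.

Using Lemma~\ref{l:circuit}, draw the two circuits in disjoint squares inside an $m\times m$ array of cells. Join the two copies of each bit of $J$ and of $\rho$ by a wire. Lead each bus bit by a wire to the appropriate side of the array, where it runs off the edge, with corresponding bits at the same offset on opposite sides. These $O(k)$ wires stay outside the two squares once they have left them, and they meet one another only at free crossings. We arrange that the outermost ring of cells contains nothing but the straight pieces of wire running off the edge, and that the four corner cells are empty. All this needs a square of side polynomial in $k$, so it is possible once $k$ is large. Fix such a $k$.

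Finally, mark with the symbol $P_s$ the west end of the distinguished segment of the $s$-th parameter bit in the position circuit. The resulting picture is the \emph{module}. For $i\in[0,m)^2$, let $\tau(i)\in\{0,1\}^k$ be the name of the content of its cell $i$. There is no circularity here, since the module was drawn without reference to $\tau$.

\subsection{Proof of Theorem~\ref{t:exists}}

Form a network on $m^2\times m^2$ cells by placing $m\times m$ copies of the module side by side. In the copy indexed by $J$, replace the symbols $P_s$ by sources which set the parameters to $(J,\tau(J))$. The cell $mj+i$ of this network then has kind
\begin{equation}\label{e:kind}
K(\tau(i),j,\tau(j)).
\end{equation}
Masking gives a rule $\rho(p)$ at each of the $N\times N$ sites. Let $\cT$ be the set of tiles
\[
t=\bigl((p-e_1,v^\sw),\ (p,v^\se),\ (p-e_2,v^\so),\ (p,v^\sn)\bigr),
\]
where $p\in(\Z/N\Z)^2$ and $(v^\sw,v^\se,v^\so,v^\sn)\in\rho(p)$. Put $\pos t:=p$ and $\val t:=(v^\sw,v^\se,v^\so,v^\sn)$. The set $\cT$ is nonempty, and (B1) is immediate.

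\smallskip
\emph{Proof of {\rm(B2)} and {\rm(B3)}.} Adjacent modules share a bus. So, by (M5), in a solution of the network all modules have the same record. Applying (M2) in the modules $J=i$ and $J=j$ gives $\alpha=\tau(i)$ and $\beta=\tau(j)$. By (M3) and \eqref{e:kind}, $\rho=\rho(p)$ in every module. By (M1) and (M4), the four colours of the record therefore form a tile $t\in\cT$.

Conversely, given $t\in\cT$, these formulae define a record, a set $\rho$, and buses satisfying (M1)--(M5) in every module. By Lemma~\ref{l:circuit} they extend to exactly one solution. So solutions correspond bijectively to tiles. By Lemma~\ref{l:mask}(i), they also correspond bijectively to the defect-free $N\times N$ blocks whose tile at $p$ has position $p$. Let $\sigma(t)$ be the block corresponding to $t$.

By (M5), the wires running off any side of the network carry $m$ copies of the code of the colour of $t$ on that side, padded with zeros. The format is the same on opposite sides. This proves (B2). The cells along a side of the network contain nothing but these wires, and the corner cells are empty. This proves (B3).

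\smallskip
\emph{Proof of {\rm(B4)}.} The \emph{record of} $t$ means the record just described. Consider the following three types of function of $t\in\cT$:
\begin{enumerate}[label=\rm(\Roman*)]
\item functions of $\pos t$;
\item functions of the pair $(\rho(\pos t),\val t)$;
\item functions of one position bit of the record of $t$ and one of the four values of $t$.
\end{enumerate}

\smallskip
\emph{Claim 1. For each site $q$ and each $f\colon\cT\to\R$, the function $t\mapsto f(\sigma(t)_q)$ is of one of these types.}

The tile $\sigma(t)_q$ is determined by $q$ and the values of the segments, at most two, that pass through the cell containing $q$. Within a given module the parameters do not depend on $t$. The remaining inputs of the position circuit are functions of $\pos t$. By the uniqueness in Lemma~\ref{l:circuit}, so are the values of all segments in its square, and this gives type (I). In the same way, a cell in the square of the value circuit gives type (II).

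Outside the two squares, each wire carries a constant, a bit of $\rho(\pos t)$, a position bit of the record, or a value bit of the record. If no wire through the cell carries a value bit, we obtain type (I). If none carries a position bit, we obtain type (II). Otherwise there is one of each, and we obtain type (III). This proves Claim~1.

\smallskip
\emph{Claim 2. If $f$ is of one of the three types, then $\cR f$ is trivial.}

For type (I), $\cR f$ is constant, since each position occurs once in $\sigma(t)$. For type (II), it is constant by Lemma~\ref{l:mask}(ii).

For type (III), let $\kappa(p)$ be the position bit in question, regarded as an $N\Z^2$-periodic function of $p\in\Z^2$. By \eqref{e:code} and (M1), $\kappa(p)$ is a function of one of
\[
(p_1+p_2)\bmod7,\qquad (p_1-p_2)\bmod7,\qquad \lfloor(p+\delta)/7\rfloor\ \text{ with }\delta\in\{0,-e_1,-e_2\},
\]
where the floor is taken coordinatewise. The last case includes the bits of $\alpha=\tau(i)$ and $\beta=\tau(j)$. In each case, $\kappa$ takes the same multiset of values on each of the rows $b=1,\dots,6$ of a $7\times7$ block. In the first two cases this is because a row runs through all residues modulo $7$. In the third it is because $\lfloor(p_2+\delta_2)/7\rfloor$ is the same on these six rows. The same holds for $\kappa(\cdot+e_1)$.

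Suppose that $f=F(\kappa,v^\se)$. Then $\cR f$ is constant by Lemma~\ref{l:mask}(iii).

Suppose that $f=F(\kappa,v^\sw)$. Write $v_p$ for the quadruple of values of $\sigma(t)_p$. Inside the block we have $v_{p+e_1}^\sw=v_p^\se$, so by the periodicity of $\kappa$,
\begin{align*}
\cR f(t)={}&\sum_{p\in[0,N)^2}F\bigl(\kappa(p+e_1),v_p^\se\bigr)\\
&+\sum_{l=0}^{N-1}F\bigl(\kappa(0,l),v_{(0,l)}^\sw\bigr)-\sum_{l=0}^{N-1}F\bigl(\kappa(0,l),v_{(N-1,l)}^\se\bigr).
\end{align*}
The first sum is constant by Lemma~\ref{l:mask}(iii). The other two are one and the same function of a colour, evaluated at $t^\sw$ and at $t^\se$ respectively. So $\cR f$ is trivial.

The north and south values are treated in the same way, with columns in place of rows. This proves Claim~2.

\smallskip
By Claim~1, for any $f$ the function $\cR f$ is a sum of functions of the three types. By Claim~2, $\cR^2f$ is trivial. This proves (B4), and completes the proofs of Theorems~\ref{t:exists} and~\ref{t:B}. \qed

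\section{Individual TPO: subshifts of finite type}\label{s:individual}

We now transfer stability to higher dimensions and to other alphabets.

\begin{lemma}\label{l:dimension}
For each $d\ge2$ there is a stable subshift of finite type in $\cT^{\Z^d}$ with no periodic configuration.
\end{lemma}

\begin{proof}
Let $D^{(d)}$ consist of those $x$ whose restriction to $\Z^2\times\{0\}$ has a defect at the origin, or for which $x_0\ne x_{e_i}$ for some $i\ge3$. It defines the subshift of tilings extended constantly in the directions $e_3,\dots,e_d$, which has no periodic configuration.

Given $\phi$ of radius $r$, let $\phi'(x)$ be the value of $\phi$ at the constant extension of $x|_{\Z^2\times\{0\}}$. Then $\phi(x)=\phi'(x)$ unless $x$ has a defect in $B_r$. Hence $\nu(\phi)-\nu(\phi')=O(r^d\|\phi\|_\infty\nu(D^{(d)}))$. Now apply Theorem~\ref{t:B}(ii) to $\phi'$ and the marginal of $\nu$ on $\Z^2\times\{0\}$.
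\end{proof}

A map $w\colon\cT\to\cA^{[0,L)^d}$ extends by concatenation to a map from $\cT^{\Z^d}$ to $\cA^{\Z^d}$.

\begin{lemma}\label{l:recode}
Let $X\subseteq\cT^{\Z^d}$ be a stable subshift, defined by $D$, with measure $\mu$ and with no periodic configuration. Suppose that $(v,x)\mapsto S^vw(x)$ is injective on $[0,L)^d\times X$. Then its image $Y$ is a stable subshift of finite type with no periodic configuration.
\end{lemma}

\begin{proof}
By injectivity, every period of $S^vw(x)$ is $L$ times a period of $x$. So $Y$ has no periodic configuration.

By compactness there is $R\ge L$ such that the restriction of $S^vw(x)$ to $B_R$ determines $v$ and $x_0$. For any $y\in\cA^{\Z^d}$, call $n$ a \emph{corner of type $t$} if $S^ny$ agrees on $B_R$ with $w(x)$, for some $x\in X$ with $x_0=t$. Let $R_0\ge1$ be a radius for $\one_D$, and put $R':=R+L(R_0+1)$. Let $D'$ be the set of $y$ whose restriction to $B_{R'}$ does not occur in $Y$.

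Consider a box containing no $D'$-defect of $y$. Comparing overlapping windows shows that the corners in this box are the points of a single coset of $L\Z^d$. Moreover $y$ is there the concatenation of the blocks $w(t)$ given by their types, and these types form a pattern with no $D$-defect. In particular $D'$ defines $Y$.

Let $\nu\in\cM(\cA^{\Z^d})$ and $\ve:=\nu(D')$, and let $E$ be the event that the origin is a corner. Let $\phi$ have radius $r\ge1$. The function
\[
\hat\phi(x):=\sum_{v\in[0,L)^d}\phi(S^vw(x))
\]
on $\cT^{\Z^d}$ has radius $r+1$. Take independent samples $y$ of $\nu$ and $z$ of $\mu$. Let $x'_n$ be the type of $Ln$ if $Ln$ is a corner of $y$, and let $x'_n:=z_n$ otherwise. The law $\nu'$ of $x'$ is shift-invariant.

Outside an event of probability $O(r^d\ve)$, exactly one point of $(-L,0]^d$ is a corner. Outside such an event, moreover, the points $Ln$ with $n\in B_{r+R_0}$ are either all corners, or none of them is. It follows that $\nu(E)=L^{-d}+O(\ve)$ and $\nu'(D)=O(\ve)$. It also follows that, up to errors $O(r^d\ve\|\phi\|_\infty)$,
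\[
\nu(\phi)=\EE\bigl[\one_E\,\hat\phi(x')\bigr]
\qquad\text{and}\qquad
\nu'(\hat\phi)=\EE\bigl[\one_E\,\hat\phi(x')\bigr]+(1-\nu(E))\,\mu(\hat\phi).
\]
Since $X$ is stable, $\nu'(\hat\phi)=\mu(\hat\phi)$ up to an error of the same order. Therefore
\[
\nu(\phi)=L^{-d}\mu(\hat\phi)+O(r^d\ve\|\phi\|_\infty).
\]
The map $\phi\mapsto L^{-d}\mu(\hat\phi)$ is integration against an invariant measure on $Y$, so $Y$ is stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Let $y\in\Sigma$ be periodic, and let $y'\in\Sigma$ differ from it exactly on a nonempty finite set $E$. After a translation we may choose $\ell$ such that $\ell\Z^d$ fixes $y$ and $E\subseteq[0,\ell)^d$. Since $\Sigma$ is of finite type, if $\ell$ is large then the modification from $y$ to $y'$ can be made simultaneously at the translates of $E$ by any subset of $\ell\Z^d$, and the result lies in $\Sigma$.

Let $X$ be given by Lemma~\ref{l:dimension}, and number the tiles $1,\dots,|\cT|$. Let $L$ be a large multiple of $\ell$. Define $w(t)$ to be $y|_{[0,L)^d}$, modified on $E_t:=E\cup(E+t\ell e_1)$. Then $w(X)\subseteq\Sigma$.

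Suppose that $S^vw(x)=S^{v'}w(x')$ with $v,v'\in[0,L)^d$. The $\ell\Z^d$-periodic configurations $S^vy$ and $S^{v'}y$ agree outside a set of density at most $4|E|L^{-d}<\ell^{-d}$, so they are equal. Hence the two sets of modified sites coincide. For large $L$, this set splits uniquely into clusters of diameter less than $L/4$ at mutual distances greater than $L/2$. Each cluster is a translate of some $E_t$, and it determines both $t$ and the translation. So $v=v'$ and $x=x'$.

Lemma~\ref{l:recode} now gives a stable subshift $Y\subseteq\Sigma$ with no periodic configuration, defined by a clopen set $D'$. The theorem follows from Lemma~\ref{l:lock} with $F=\one_{D'}$ and $\phi_0=-F$.
\end{proof}

\section{Joint TPO: coupled expanding maps}\label{s:joint}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Let $\cT$, $X$ and $\mu$ be as in Theorem~\ref{t:B}, and let $\lambda\ge2|\cT|+3$. Identify the tiles with the digits $2,4,\dots,2|\cT|$ of the alphabet $\cA:=\{-1,0,\dots,\lambda\}$. Let $D\subset\cA^{\Z^2}$ be the set of $\omega$ for which $\omega_0,\omega_{e_1},\omega_{e_2}$ are not all tiles, or do not match. Then $X$ is stable in $\cA^{\Z^2}$. Indeed, replacing every other letter by a fixed tile changes the integral of a function $\phi$ of radius $r$ by $O(r^2\|\phi\|_\infty\nu(D))$, and produces defects of density at most $\nu(D)$.

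\smallskip
\emph{Coding.} Suppose that $\psi$ has supremum norm and Lipschitz constant at most $1$. For $\omega\in\cA^{\Z^2}$, the equations
\begin{equation}\label{e:coding}
\lambda z_n^k+\psi(S^nz^k)=z_n^{k+1}+\omega_{(n,k)},\qquad n\in\Z,\ k\ge0,
\end{equation}
have a unique bounded real solution, by the contraction principle in the supremum norm. This solution is within $\|\psi\|_\infty/(\lambda-1)$ of the solution for $\psi=0$, which is
\begin{equation}\label{e:base}
z_n^k=\sum_{j\ge0}\omega_{(n,k+j)}\lambda^{-j-1}\in\Bigl[-\frac1{\lambda-1},\,1+\frac1{\lambda-1}\Bigr].
\end{equation}
Put $\Pi_\psi(\omega):=z^0\bmod1$. Then $\Pi_\psi S^{e_1}=S\Pi_\psi$ and $\Pi_\psi S^{e_2}=T_\psi\Pi_\psi$. The map $\Pi_\psi$ is onto: lifting any $T_\psi$-orbit to $[0,1)^\Z$ gives a solution of \eqref{e:coding} with digits in $\cA$.

Suppose that $\omega$ and $\tilde\omega$ agree on $B_r$, and put $\delta_k:=\sup_n\theta^{|n|}|z_n^k-\tilde z_n^k|$. Since $\theta^{|n|}\theta^{|j|}\le\theta^{|n+j|}$, equation \eqref{e:coding} gives
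\[
\lambda\delta_k\le\delta_k+\delta_{k+1}+(\lambda+1)\theta^r\qquad\text{for }0\le k\le r.
\]
The $\delta_k$ are uniformly bounded, so
\begin{equation}\label{e:holder}
\delta_0=O\bigl(\theta^r+(\lambda-1)^{-r}\bigr),
\end{equation}
uniformly in $\psi$. In particular $\Pi_\psi$ is continuous. Every measure invariant under $S$ and $T_\psi$ is therefore the image of a measure in $\cM(\cA^{\Z^2})$: take any lift, average it over $[0,n)^2$, and pass to a limit.

\smallskip
\emph{The potential.} The intervals $I_t:=[t/\lambda,(t+1)/\lambda]$, for $t\in\cT$, are disjoint subsets of $[2/\lambda,1-2/\lambda]$. Consider the closed set of $(x_0,x_1)\in\TT^2$ such that
\[
x_0\in I_t,\qquad x_1\in I_{t'},\qquad \lambda x_0\in I_{t''},
\]
for some tiles with $t^\se=(t')^\sw$ and $t^\sn=(t'')^\so$. Let $\Phi\ge0$ be a $C^\infty$ function on $\TT^2$ vanishing exactly on this set. Put $\phi_0(x):=-\Phi(x_0,x_1)$ and $F:=-\phi_0\circ\Pi_0$.

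If $\omega\in X$, then by \eqref{e:base} the number $z_n^k$ lies in $I_{\omega_{(n,k)}}$, at distance at least $2/\lambda^2$ from its endpoints. So $F=0$ on $X$.

Conversely, let $\psi=0$, and suppose that $z_n^k$ and $z_n^{k+1}$ lie modulo $1$ in $I_t$ and $I_{t''}$. By \eqref{e:base} they lie in these intervals as real numbers, so the integer $\omega_{(n,k)}=\lambda z_n^k-z_n^{k+1}$ equals $t$. Consequently, if $F$ vanishes at $\omega$, $S^{e_1}\omega$ and $S^{e_2}\omega$, then $\omega\notin D$. By compactness, $F+F\circ S^{e_1}+F\circ S^{e_2}\ge3c\,\one_D$ for some $c>0$. Thus $\nu(F)\ge c\,\nu(D)$ for every invariant $\nu$.

\smallskip
\emph{Joint perturbation.} As $(\psi,\phi)\to(0,\phi_0)$, the function $\phi\circ\Pi_\psi+F$ tends to $0$ uniformly. By \eqref{e:holder}, its variations are bounded by a fixed geometric sequence. So it tends to $0$ in $\cV(\cA^{\Z^2})$, by dominated convergence. By Lemma~\ref{l:lock}, for $(\psi,\phi)$ near $(0,\phi_0)$ the only maximizing measure for $\phi\circ\Pi_\psi$ is $\mu$. Hence $(\Pi_\psi)_*\mu$ is the only $(T_\psi,\phi)$-maximizing measure.

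Finally, let $x=\Pi_\psi(\omega)$ with $\omega\in X$. For small $\psi$ we still have $z_n^k\in I_{\omega_{(n,k)}}$, so $x$ determines $\omega$ on the half-plane $k\ge0$. If $T_\psi^kx=S^ix$, then $\omega_{(n,j+k)}=\omega_{(n+i,j)}$ for all $n\in\Z$ and $j\ge0$. Any limit point of $S^{je_2}\omega$, as $j\to+\infty$, is then a tiling with period $(-i,k)$. By Theorem~\ref{t:B}(i), $(i,k)=(0,0)$.
\end{proof}

\section{Typical zero-entropy optimization}\label{s:entropy}

The proof in \cite{Mo08} rests on approximation by periodic orbits, which is not available here. Instead we resample a maximizing measure inside large cubes, and compare pattern counts using a random perturbation. For $d=1$, random perturbations and pattern counts are also the tools of \cite{HKL26}.

Fix $\Sigma$ and $\theta$ as in Theorem~\ref{t:D}, with $|\cA|\ge2$. For $h>0$, let $\cZ_h$ be the set of $\phi\in\Lip_\theta(\Sigma)$ having a maximizing measure of entropy at least $h$. It is closed, because entropy is upper semi-continuous on $\cM(\Sigma)$. Let $g$ be the random function of radius $r$ which assigns independent uniform signs $\pm1$ to the patterns on $B_r$.

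\begin{lemma}\label{l:gain}
For each $h>0$ there is $c>0$ such that, for all sufficiently large $r$, all $\phi\in\cZ_h$ and all $u>0$,
\[
\EE\,Q(\phi+ug)\ge Q(\phi)+cur^{-d}-2\|\phi\|_\theta\,\theta^{2r}.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be a maximizing measure for $\phi$ of entropy at least $h$. Fix an integer $K>8$ with $8d\log|\cA|\le Kh/4$, and partition $\Z^d$ into cubes of side $L:=Kr$. The \emph{core} of a cube $B$ is the set of $n$ with $n+B_{4r}\subseteq B$, and the \emph{frame} is the rest of $B$. The frame has at most $8dL^d/K$ sites.

Let $x$ be a sample of $\mu$. For each cube $B$, independently given $x$, draw a pattern $x'_B$ from the conditional law of $x_B$ given its frame. The pair $(x_B,x'_B)$ is exchangeable. For large $r$, replacing $x_B$ by $x'_B$ in any family of cubes gives a point of $\Sigma$, since $\Sigma$ is of finite type.

Let $\mathbf n$ and $\mathbf n'$ be the vectors counting the occurrences of each pattern of shape $B_r$ inside $x_B$ and $x'_B$. The cube is covered by at most $K^d$ translates of $B_r$ lying in it, and $\mathbf n$ has at most $L^d$ nonzero entries. So the Shannon entropies satisfy $H(x_B\mid\mathbf n)\le K^d\log L^d$. Also $H(x_B)\ge hL^d$, and the frame has entropy at most $hL^d/4$. Hence $H(\mathbf n\mid\text{frame})\ge hL^d/2$ for large $r$. Given the frame, $\mathbf n$ and $\mathbf n'$ are independent, so Fano's inequality gives
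\[
hL^d/2\le H(\mathbf n\mid\mathbf n')\le\log2+\mathbb P(\mathbf n\ne\mathbf n')\,L^d\log|\cA| .
\]
Thus $\mathbb P(\mathbf n\ne\mathbf n')\ge c_0:=h/(3\log|\cA|)$ for large $r$.

Choose $\phi'$ of radius $2r$ with $\|\phi-\phi'\|_\infty\le\|\phi\|_\theta\theta^{2r}$. For a function $\chi$ of radius $2r$, let $\Delta_B(\chi)$ be the change in $\sum_{n\in B}\chi(S^nx)$ caused by replacing $x_B$ with $x'_B$. It depends only on $(x_B,x'_B)$, and changes sign when they are exchanged. Replacements in other cubes do not affect this sum.

Given $g$, make the replacement in exactly those cubes where $\Delta_B(\phi'+ug)>0$, and average the resulting law over the translations in $[0,L)^d$. This gives $\nu\in\cM(\Sigma)$ with
\[
\nu(\phi'+ug)=\mu(\phi'+ug)+\tfrac12L^{-d}\,\EE_{x,x'}\bigl|\Delta_B(\phi')+u\Delta_B(g)\bigr| .
\]
Now $\Delta_B(g)$ is a sum of independent signs, with the entries of the integer vector $\mathbf n'-\mathbf n$ as coefficients. If one of these entries is nonzero, averaging over the corresponding sign shows that $\EE_g|\Delta_B(\phi')+u\Delta_B(g)|\ge u$. Since $\EE_g\mu(g)=0$, the lemma follows with $c=c_0/(2K^d)$.
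\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}]
It suffices to show that each $\cZ_h$ has empty interior. Suppose that $\phi$ is an interior point. For large $r$ put $n:=r^{4d}$ and $u:=\theta^r/n^2$, and let $g_1,\dots,g_n$ be independent copies of $g$. Since $\|g_j\|_\theta\le3\theta^{-r}$, each of the functions
\[
\phi_j:=\phi+u(g_1+\dots+g_j),\qquad 0\le j\le n,
\]
lies within $3/n$ of $\phi$, and hence in $\cZ_h$. Apply Lemma~\ref{l:gain} $n$ times. As $\theta^{2r}=o(ur^{-d})$, for large $r$ we obtain
\[
\EE\,Q(\phi_n)-Q(\phi)\ge\tfrac12cunr^{-d}=\tfrac12cur^{3d}.
\]
On the other hand, $g_1+\dots+g_n$ takes at most $|\cA|^{(2r+1)^d}$ values, each a sum of $n$ independent signs. The standard bound for the expected maximum of such sums gives
\[
\EE\,Q(\phi_n)-Q(\phi)\le u\sqrt{2n\log\bigl(2|\cA|^{(2r+1)^d}\bigr)}=O(ur^{5d/2}).
\]
For large $r$ these two estimates are incompatible.
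\end{proof}

\subsection{A locking question in higher dimensions}

For $d=1$, a typical maximizing measure is both periodic and locally constant as a function of the potential. Theorem~\ref{t:A} shows that for $d\ge2$ the second property does not imply the first. It may be that the second is the one which generalises.

\begin{question}
For $d\ge2$, is there an open dense subset of $\Lip_\theta(\{0,1\}^{\Z^d})$ on which the maximizing measure is unique and locally constant?
\end{question}

\end{document}
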